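# Gopakumar–Vafa invariants of Calabi–Yau fourfolds from one-dimensional stable sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus zero conjecture of Cao–Maulik–Toda and the genus one descendent conjecture of Cao–Toda, for every projective Calabi–Yau fourfold and every curve class. Together they recover the Klemm–Pandharipande invariants from moduli spaces of one-dimensional stable sheaves.

## 1. Introduction

Let $X$ be a smooth quasi-projective complex fourfold with a nowhere vanishing 4-form $\Omega$. Let $\beta\in H_2(X,\mathbb Z)$ be a nonzero effective class whose variety $\mathrm{Chow}_\beta(X)$ of compact 1-cycles is projective. This is automatic if $X$ is projective. Homology otherwise has rational coefficients, and dimensions are complex unless stated to be real.

Klemm and Pandharipande [KP] define invariants $n_{0,\beta}$ and $n_{1,\beta}$ by
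$$GW_{0,\beta}(\gamma_1,\dots,\gamma_n)=\sum_{k\beta'=\beta}k^{n-3}\,n_{0,\beta'}(\gamma_1,\dots,\gamma_n),\tag{1}$$
$$GW_{1,\beta}=\sum_{k\beta'=\beta}\Big[\frac{\sigma(k)}k\,n_{1,\beta'}+\frac1{24k}\Big(\sum_{\beta_1+\beta_2=\beta'}m_{\beta_1,\beta_2}-n_{0,\beta'}(c_2(X))\Big)\Big].\tag{2}$$
Here $\sigma(k)=\sum_{j\mid k}j$, and pairs are ordered. The meeting number $m_{\beta_1,\beta_2}$ vanishes unless both classes are nonzero and effective. Let $s_\beta\in H_4(X)$ represent $\gamma\mapsto n_{0,\beta}(\gamma)$. Then
$$\begin{aligned}m_{\beta_1,\beta_2}&=s_{\beta_1}\cdot s_{\beta_2}+m_{\beta_1,\beta_2-\beta_1}+m_{\beta_1-\beta_2,\beta_2}\qquad(\beta_1\ne\beta_2),\\ m_{\beta,\beta}&=s_\beta\cdot s_\beta+n_{0,\beta}(c_2(X))-\sum_{\beta_1+\beta_2=\beta}m_{\beta_1,\beta_2}.\end{aligned}\tag{3}$$

In this paper a *stable sheaf* is a coherent sheaf with compact one-dimensional support and $\chi=1$, all of whose proper subsheaves have $\chi\le0$. Let $M_\beta$ be the moduli space of stable sheaves of class $\beta$. An orientation gives a class $[M_\beta]^{\rm vir}\in H_2(M_\beta)$ [BJ, OT1]. Normalise the universal sheaf $\mathbb F$ by $\det R\pi_{M*}\mathbb F\cong\mathcal O$, and put
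$$\tau_j(\gamma)=\pi_{M*}\big(\pi_X^*\gamma\cup\mathrm{ch}_{3+j}(\mathbb F)\big).$$

**Theorem.** *There is an orientation of $M_\beta$, defined uniformly in $X$ and $\beta$, with both of the following properties.*

**(A)** *For all $\gamma_i\in H^*(X)$,*
$$\int_{[M_\beta]^{\rm vir}}\tau_0(\gamma_1)\cdots\tau_0(\gamma_n)=n_{0,\beta}(\gamma_1,\dots,\gamma_n).$$

**(B)** *For all $\alpha\in H^2(X)$ with $\alpha\cdot\beta\neq0$,*
$$\int_{[M_\beta]^{\rm vir}}\tau_1(\alpha)=\frac{n_{0,\beta}(\alpha^2)}{2\,\alpha\cdot\beta}-\sum_{\beta_1+\beta_2=\beta}\frac{(\alpha\cdot\beta_1)(\alpha\cdot\beta_2)}{4\,\alpha\cdot\beta}\,m_{\beta_1,\beta_2}-\sum_{k\beta'=\beta}(\alpha\cdot\beta')\,n_{1,\beta'}.$$

Part (A) is [CMT, Conjecture 0.2]. Part (B) is [CT1, Conjecture 0.2].

### Previous results

Both conjectures were checked in examples in [CMT, CT1], including multiple fibre classes of an elliptic fibration. Recently Cao [Cao] proved (A) in all degrees for $\mathcal O_{\mathbb P^2}(-1)\oplus\mathcal O_{\mathbb P^2}(-2)$. Chung and Lee [CL] proved (A) up to degree four for the local quadric threefold.

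The strongest general result is due to Karpov and Thimm [KT]. They prove the correspondence between Gopakumar–Vafa invariants and *stable pairs with primary insertions*, and deduce integrality. Their correspondence does not concern $M_\beta$ or descendents. Part (A) is linked to it by the wall-crossing formula conjectured in [CT3], whereas (B) involves an insertion that does not come from the space of cycles. To my knowledge, both (A) and (B) were open for general $X$.

### Method and credits

Our argument has a parallel in the proof of the main theorem of Cao–Toda [CT2], which treats curves with normal bundle $\mathcal O(-1,-1,0)$ contracted by a birational map. There the insertions confine the integral to unthickened stable objects of the local model. These objects are unobstructed, so only the fundamental class of that locus contributes, however singular the rest of the moduli space is.

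We construct an insertion with the same effect for arbitrary $X$. It lives on a family of noncompact deformations of $X$, built with Pardon's regluing and graph trick [Pa]. Volume-preserving transversality and the resulting three types of curves also appear in [KT]. The computations in §5 make rigorous the heuristics of [KP, CMT, CT1].

Two further steps are needed for stable sheaves.

- We construct their virtual class in the analytic family. Karpov [Ka2] does this for stable pairs using derived manifolds, because analytic spaces lack global resolutions. Our cycle space is Stein, so resolutions exist and a direct construction is possible.
- We prove that elliptic curves of every multiplicity contribute with the sign opposite to that of rational curves.

We use Karpov's orientation theorem [Ka1], stated as Theorem 2.2. We do not use the main theorems of [KT] or [Ka2]. For relative cycle spaces and Gromov–Witten classes in analytic families, see [Pa].

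## 2. Orientations and signs

Let $\mathbb F$ be a flat family of stable sheaves, parametrised by a complex space $M$, on a family of complex fourfolds with volume forms. Put
$$\mathbb T=\big(\tau^{[1,3]}R\pi_{M*}R\mathcal Hom(\mathbb F,\mathbb F)\big)[1].$$
This complex is perfect of amplitude $[0,2]$ and is self-dual by relative Serre duality [RR]. At a point $m$, the group $H^1=\mathrm{Ext}^2$ carries a nondegenerate quadratic form $q$, and $2\,\mathrm{ext}^1-\mathrm{ext}^2=2$.

Suppose $\mathbb T$ is represented by vector bundles $A^0\to A^1\to A^2$. Write $\mathrm{Im}_m\subset\mathrm{Ker}_m\subset A^1_m$ for the coboundaries and cocycles. Following [BJ], call a real subspace $\Pi\subset A^1_m$ *admissible* if:

- $\Pi+\mathrm{Ker}_m=A^1_m$;
- $\Pi\cap\mathrm{Ker}_m$ maps isomorphically to a maximal negative definite subspace $\bar\Pi$ of $(\mathrm{Ext}^2,\mathrm{Re}\,q)$.

There is then an exact sequence
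$$0\to\mathrm{Im}_m\to A^1_m/\Pi\to\mathrm{Ext}^2/\bar\Pi\to0,\tag{4}$$
so $A^1_m/\Pi$ has real dimension $2\operatorname{rk}A^0-2$.

**Lemma 2.1.** *Continuous admissible subbundles $\Pi\subset A^1$ exist and are unique up to homotopy.*

*Proof.* At a point, one chooses $\bar\Pi$, then a lift of it to $\mathrm{Ker}_m$, then a complement to $\mathrm{Ker}_m$ modulo that lift. Each choice is contractible.

Admissibility is open in the real Grassmann bundle. To see this, split off an acyclic complex near $m$, leaving a complex whose differentials vanish at $m$. The latter is self-dual, so its middle term $E$ is an orthogonal bundle with $\mathrm{Ker}=\mathrm{Im}^\perp$. A subspace close to $\Pi$ induces a negative definite subspace $\Pi'\subset E_{m'}$ of real dimension $\operatorname{rk}E$. The space $\Pi'\cap\mathrm{Im}^\perp$ has real dimension at least $\operatorname{rk}E-2\dim\mathrm{Im}=\mathrm{ext}^2$. It injects into $\mathrm{Ext}^2$ with negative definite image. So equality holds, which gives admissibility.

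An open subset of a fibre bundle that has contractible fibres is a Serre fibration [We, Lemma 2.2]. Since $M$ is triangulable, the lemma follows. ∎

An orientation of $\mathbb T$ in the usual determinantal sense is equivalent to an orientation of $A^1/\Pi$ [BJ, OT2]. By (4), it orients $\mathrm{Ext}^2/\bar\Pi$. A maximal isotropic complex subspace $\Lambda\subset\mathrm{Ext}^2$ maps isomorphically to this quotient. It therefore has a *sign*, even when $\mathrm{Ext}^2=0$. Two such subspaces have the same sign exactly when $\dim\Lambda/(\Lambda\cap\Lambda')$ is even.

We use the following special case of [Ka1, Theorem 1.1 and §5].

**Theorem 2.2 (Karpov).** *On a complex analytic Calabi–Yau fourfold $Y$ with $H^3_c(Y,\mathbb Z)=H^4_c(Y,\mathbb Z)=0$, the stack of compactly supported perfect complexes has a canonical orientation. These orientations are compatible with volume-preserving open embeddings and with topologically locally trivial families.*

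A neighbourhood that deformation retracts onto a compact curve satisfies the hypothesis, by Poincaré duality. Any family of fourfolds is smoothly trivial near such a curve. So, as for stable pairs in [Ka1, Theorem 1.3], all families of stable sheaves are oriented, compatibly with base change and open embeddings.

Suppose a stable sheaf $F$ is a vector bundle $V$ of rank $r$ on a smooth curve $C$ of genus $g$, with normal bundle $N_C$. The local-to-global spectral sequence gives
$$0\to H^1(\mathcal End\,V\otimes N_C)\to\mathrm{Ext}^2(F,F)\to H^0(\mathcal End\,V\otimes\Lambda^2N_C)\to0.\tag{5}$$
The first term $\Lambda_C$ is isotropic because $C$ has no coherent $H^2$. It has half the dimension by Serre duality. Let $\epsilon(F)$ be its sign.

**Proposition 2.3.** *After possibly reversing all orientations simultaneously, $\epsilon(F)=1$ when $g=0$, and $\epsilon(F)=-1$ when $g=1$, for every rank.*

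*Proof.* Let $\mathbb G\to\mathbb T$ be a morphism from a perfect complex of amplitude $[0,1]$. Suppose that at each point it is an isomorphism on $H^0$ and identifies $H^1$ with a maximal isotropic subspace $\Lambda_m$. Then the sign of $\Lambda_m$ is locally constant. Indeed, locally the morphism is a chain map $G^\bullet\to A^\bullet$ with $G^0=A^0$. By (4), $G^1\to A^1/\Pi$ is an isomorphism of real bundles whose sign at $m$ is that of $\Lambda_m$.

Apply this to $\mathbb G=(\tau^{\ge1}R\pi_{M*}\tau^{\le1}R\mathcal Hom(\mathbb F,\mathbb F))[1]$. It shows that $\epsilon$ is constant in connected families of bundles on smooth curves. Deform the fourfold to the normal bundle of $C$, rescaling its volume form. The data $(C,N_C,\det N_C\cong K_C,V)$ with fixed $g$ and $r$ form a connected stack. Hence $\epsilon=\epsilon(g,r)$. If $g=0$, then $r=1$.

Now take the fourfold $K_{\mathbb P^3}$ and a stable sheaf $F$ on its zero section. Stability gives $\mathrm{Hom}(F,F(-4))=0$, and hence $\mathrm{Ext}^3_{\mathbb P^3}(F,F)=0$. So the first paragraph applies to $\mathbb G=(\tau^{\ge1}R\mathrm{Hom}_{\mathbb P^3}(F,F))[1]$. The sign $\epsilon'(F)$ of $\Lambda'=\mathrm{Ext}^2_{\mathbb P^3}(F,F)$ is therefore locally constant on the whole moduli space of stable sheaves on $\mathbb P^3$.

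For a bundle on a smooth curve, $\Lambda'\cap\Lambda_C=H^1(\mathcal End\,V\otimes N_{C/\mathbb P^3})$. Its codimension in $\Lambda_C$ is
$$h^1(\mathcal End\,V(-4))=r^2(4\deg C+g-1).$$
Thus $\epsilon=(-1)^{r(g-1)}\epsilon'$.

The moduli space of stable sheaves of degree $3r$ on $\mathbb P^2$ is irreducible [LP]. It contains the stable bundles of rank $r$ and degree one on a smooth cubic. It also contains $f_*\mathcal O_{\mathbb P^1}$, where $f$ is birational onto a plane curve of degree $3r$. This $f$ deforms to an embedding in $\mathbb P^3$. So $\epsilon'$ takes the same value on these elliptic and rational sheaves, and $\epsilon(1,r)=-\epsilon(0,1)$. ∎

We use this orientation from now on.

## 3. A transverse family

### 3.1 Construction

Choose a very ample divisor $H=\{h=0\}$ that contains no component of any cycle of class $\beta$. A general hypersurface of degree $k\ge\dim\mathrm{Chow}_\beta(X)$ will do, since containing a given curve imposes at least $k+1$ conditions. Put $d=H\cdot\beta$.

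Embed $\mathrm{Chow}_\beta(X)$ in $\mathbb P^N$. Let $S$ be the smooth affine variety of idempotent matrices of rank one and size $N+1$. Let $p:S\to\mathbb P^N$ take the image, and let $\iota:\mathbb P^N\to S$ be the continuous section given by orthogonal projectors. Put
$$S_0=p^{-1}(\mathrm{Chow}_\beta(X)),\qquad K=\iota(\mathrm{Chow}_\beta(X)).$$
The compact set $K$ is the minimum locus of $\operatorname{tr}(ss^*)$ on $S_0$. So it has a basis of Stein neighbourhoods in $S_0$.

We twice use the following consequence of Grauert's coherence theorem and Nakayama's lemma.

$(*)$ For a proper map with fibres of dimension at most one, $R^1$ of a coherent sheaf commutes with restriction to fibres. So it is an open condition that finitely many given classes span $H^1$ of the fibre.

Let $\mathcal U_0\subset X\times S_0$ be the universal support. Its intersection with $H\times S$ is finite over $S_0$. By Siu's theorem [Siu], this intersection has a Stein neighbourhood $W\subset X\times S$. The set $W^*=W\setminus(H\times S)$ is also Stein.

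Each thickened fibre of $\mathcal U_0$ is covered by two Stein sets: its part in $W$ and its part outside $H$. By Cartan's Theorem B, relative 2-forms on $W^*$ give all Čech classes in $H^1$ of each fibre of $\Omega^2_X/I_{\mathcal U_0}^{3d}\Omega^2_X$. By $(*)$ and compactness, there are finitely many such forms $\eta_i$ with the following property:
$$\text{the }\eta_i\text{ span }H^1(\Omega^2_X/I_C^{3d}\Omega_X^2)\text{ for }C=|p(s)|\text{ and every }s\in K.\tag{6}$$

Define a vertical vector field $v_u$ on $W^*$ by $v_u\lrcorner\,\Omega=\sum u_i\,d\eta_i$. Its flow $\phi_u^\tau$ preserves $\Omega$. Choose $\varepsilon>0$ and a relatively compact neighbourhood $O$ of $\mathcal U_0|_K$ such that $\bar O\cap\{|h|\le3\varepsilon\}\subset W$. For $u$ in a small ball, glue $O\cap\{|h|<2\varepsilon\}$ to $O\cap\{|h|>\varepsilon\}$ by $\phi_u^1$. The flow is defined near the closure of the overlap, so the gluing graph is closed and the result is Hausdorff.

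This gives a family of Calabi–Yau fourfolds
$$\mathcal X\to B=S\times(\text{ball}),\qquad\mathcal X|_{u=0}=O,\qquad b:=\dim B.$$
Write $T$ for its relative tangent bundle. The divisor $H$ extends to $\mathcal X$, since it avoids the overlap. The cocycles
$$\kappa_i=\int_0^1(\phi_u^\tau)^*\eta_i\,d\tau$$
define classes in $H^1(\mathcal X,\Omega^2_{\mathcal X/B})$. Under $\Omega^3\cong T$, the class $d\kappa_i$ is the Kodaira–Spencer class of $\partial/\partial u_i$.

After shrinking, the projection $O\to X$ extends to a continuous map $\rho:\mathcal X\to X$ with $\rho^*T_X\cong T$ topologically. We use $\rho$ to transport curve classes and insertions.

Let $Z$ be a small neighbourhood of $K$ in the relative Barlet space of 1-cycles of $\mathcal X/B$. Here $s\in K$ is identified with the cycle $p(s)$ over $(s,0)$. By Siu's theorem, $K$ has a basis of Stein neighbourhoods in $Z$. We will shrink $Z$ finitely many times.

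Addition of cycles is proper. So we may assume that every nonzero subcycle of a cycle in $Z$ is close to a subcycle of one in $K$. It then has effective class and positive $H$-degree. In particular, all multiplicities are at most $d$.

Let $\mathcal U\subset Z\times_B\mathcal X$ be the reduced universal support. Its finite thickenings are proper over $Z$, and $H$ is ample on their fibres. They are therefore *projective locally over $Z$*.

**Lemma 3.1.** *After shrinking $Z$, the $\kappa_i$ span $H^1(\Omega^2/I_C^3\Omega^2)$ for the support $C$ of every cycle in $Z$.*

*Proof.* Put $\mathcal G=\Omega^2/I_{\mathcal U}^3\Omega^2$. Its fibre $\mathcal G_z$ surjects onto $\Omega^2/I_{|z|}^3\Omega^2$. By $(*)$, it suffices to show that the $\kappa_i$ span $H^1(\mathcal G_z)$ for $z\in K$.

At a smooth point of $|z|$ of multiplicity $k\le d$, choose coordinates $(x,y)\in\mathbb C\times\mathbb C^3$ with $|z|=\{y=0\}$. Nearby cycles are multigraphs $y_1(x),\dots,y_k(x)$. For each linear form $\ell$, the holomorphic function $\prod_i\ell(y-y_i(x))$ lies in $I_{\mathcal U}$ and restricts to $\ell(y)^k$ over $z$. These powers generate $(y)^k$.

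So $I_{|z|}^{3d}\mathcal G_z$ has finite support. Hence $H^1(\mathcal G_z)$ is a quotient of the group in (6). ∎

### 3.2 Good curves

Call a connected reduced curve $C$ in a fibre of $\mathcal X$ *good* in the following three cases.

1. $C=\mathbb P^1$ and $N_C=\mathcal O\oplus\mathcal O(-1)^{2}$.
2. $C$ consists of two copies of $\mathbb P^1$ meeting in a node, $N_C=\mathcal O\oplus\mathcal O(-1,0)\oplus\mathcal O(0,-1)$, and the section of $N_C$ smooths the node to first order.
3. $C$ is smooth of genus one, and $H^0(N_C\otimes L)=0$ for all line bundles $L$ of order at most $d$.

In case 2, each component $C_i$ is good. Indeed, $N_{C_i}$ is the kernel of the map from $N_C|_{C_i}=\mathcal O^2\oplus\mathcal O(-1)$ to the smoothing line at the node, and this map is nonzero on $\mathcal O^2$.

Let $Z^c\subset Z$ be the closed set of cycles with connected support.

**Proposition 3.2.** *There is a closed analytic subset $\Sigma\subset Z^c$ of dimension at most $b-1$ such that every cycle in $Z^g:=Z^c\setminus\Sigma$ has good support.*

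*Proof.* The thickenings of $\mathcal U$ are locally projective over $Z$, so connectedness and goodness are constructible conditions. It suffices to bound the dimension of the locus of curves that are not good.

*Singularities and genus.* Let $C$ be the support of a cycle in $Z^c$, with ideal $I$. The map $d:I\Omega^2\to\Omega^3|_C=T|_C$ is $\mathcal O$-linear and generically surjective. By Lemma 3.1, the Kodaira–Spencer classes therefore span $H^1(\Gamma,f^*T)$ for every partial normalisation $f:\Gamma\to C$. So the space of such maps to fibres of $\mathcal X$ is smooth over any flat family of domains, of relative dimension $b+4\chi(\mathcal O_\Gamma)$.

Suppose the normalisation of $C$ has $k$ components and total genus $g$. Glue these components transversally along a spanning tree of their intersections in $C$. This gives a connected curve $\Gamma$ of arithmetic genus $g$ with $j\le k-1$ singular points. The stack of such curves has dimension $3g-3k+(k-1+j)$. Their images therefore depend on at most
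$$b+3-g-2k+j\ \le\ b+2-g-k$$
parameters. This is at most $b-1$ unless $(g,k)$ is $(0,1)$, $(0,2)$ or $(1,1)$. In these three cases the bounds are $b+1$, $b$ and $b$.

If $f$ is not an embedding in one of these cases, it contracts a subscheme of length two. Contracting that subscheme in $\Gamma$ lowers $\chi(\mathcal O_\Gamma)$ by one and adds at most two parameters. The dimension then drops by at least two. So we may assume $C=\Gamma$.

*Normal bundles.* Near a smooth point of $C$, a form in $I^2\Omega^2$ gives a vector field vanishing on $C$. Its linear part in the normal directions can be any traceless endomorphism of $N_C$. For example, $y_1^2\,dx\wedge dy_3$ gives a nonzero multiple of $y_1\partial_{y_2}$, and such nilpotents span $\mathfrak{sl}_3$.

Use these forms as Čech cocycles on small annuli, one on each component of $C$. By Lemma 3.1, each such cocycle is realised by a tangent vector of $B$, up to coboundaries and $I^3\Omega^2$. Along this vector, $C$ deforms trivially and $N_C$ is reglued by the chosen endomorphism.

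So, on the smooth space of embeddings of a fixed $C$, the normal bundles form a versal family of bundles with determinant $\omega_C$. In the nodal case the same holds for $N_C$ together with its quotient at the node.

On $\mathbb P^1$, every nongeneric splitting type of rank three and degree $-2$ has $h^1(\mathcal End\,N_C)\ge2$. These types therefore occur in codimension at least two. In the other two cases, goodness is a nonempty open condition on an irreducible stack of bundles, so it fails in codimension at least one. Each locus has dimension at most $b-1$. ∎

## 4. The virtual class in the family

**Lemma 4.1.** *After shrinking $Z$, the stable sheaves with cycle in $Z$ have a Hausdorff fine moduli space $M$, and $M_{\rm red}\to Z$ is proper. There is a line bundle on $M$ for which Serre's vanishing and global generation theorems hold over relatively compact Stein open subsets of $Z$.*

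*Proof.* A stable sheaf with cycle $z$ is pure, so it is killed by $I_{|z|}^d$. It thus lives on a fibre of the $d$-th thickening of $\mathcal U$, which embeds in $\mathbb P^n\times Z$ locally over $Z$. Boundedness, openness of stability, and existence and uniqueness of limits now follow from the corresponding facts on $\mathbb P^n$ [Si].

Fix $l\gg0$. In the relative Douady space [Po] of quotients of $\mathcal O(-lH)^{\oplus(ld+1)}$, take the open set of stable $F$ with a basis of $H^0(F(lH))$. The projective linear group acts freely and properly, and $M$ is the quotient. A normalised universal sheaf exists because $\chi=1$.

Simpson's determinant line bundle is defined on $M$ and is ample on the fibres over $Z$. The two theorems hold on $M_{\rm red}$ by the theorems of Grauert–Remmert and Cartan. They extend to $M$ by filtering by powers of the nilradical. ∎

After further shrinking, the usual arguments for quasi-projective schemes give three consequences.

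- $M$ is closed in an open subset $U\subset\mathbb P^n\times B$.
- $\mathbb T$ has a global resolution $A^0\to A^1\to A^2$.
- Any two such resolutions embed quasi-isomorphically, as complexes of subbundles, in a third.

The Atiyah class [BuF] gives the obstruction theory $\mathbb T^\vee\to\mathbb L_{M/B}$. As in [BF, OT1], it gives a cone $\mathfrak c\subset A^1$ of pure dimension $b+\operatorname{rk}A^0$, with $\mathfrak c_m\subset\mathrm{Ker}_m$.

**Lemma 4.2.** *The form $q$ vanishes on the image of $\mathfrak c_m$ in $\mathrm{Ext}^2$.*

*Proof.* Apply curve selection to the blow-up of $U$ along $M$. It shows that, up to scale, each element of this image is an obstruction class $\mathrm{ob}$ of the following kind. There is an arc in $B$ with parameter $t$, and a flat sheaf $F_n$ over $\mathbb C[t]/t^n$. The class $\mathrm{ob}$ obstructs its extension over $\mathbb C[t]/t^{n+1}$. Let $C$ be the reduced support.

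First, $F_n$ has a finite locally free resolution $E$ near $C$. To see this, cut $C$ along small circles around one smooth point of each component. The closed discs and their closed complement are Stein compacta, so resolutions exist near both. Near the circles the two resolutions are homotopy equivalent. They become isomorphic after adding shifts of complexes $\mathrm{id}:V\to V$. Bundles near these circles are trivial by the Oka–Grauert principle, so the added summands extend to both pieces. The resolutions then glue.

Choose a neighbourhood $Y$ of $C$ that deformation retracts onto $C$. Trivialise the family smoothly over $Y$ and formally in $t$, and work modulo $t^{2n+1}$. The volume form becomes a closed form $\Omega_t$ in the de Rham algebra $\mathcal A=\mathcal A^*(Y)[t]/t^{2n+1}$. The relative Dolbeault algebra $\mathcal D$ is the quotient of $\mathcal A$ by the ideal generated by the $(1,0)$-forms. This ideal annihilates $\Omega_t$.

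The sum $d_E+\bar\partial$ is a flat superconnection of total degree one over $\mathcal D/t^n$. The kernel $J$ of $\mathcal A\to\mathcal D/t^n$ is nilpotent. Away from $C$, the complex $E$ is contractible, so each complex $\mathcal End\,E\otimes J^i/J^{i+1}$ is acyclic there. By induction on $i$, the superconnection has a flat lift to $\mathcal A$ away from $C$.

Use a cutoff function to patch this lift with any lift near $C$. The resulting superconnection has compactly supported curvature $\Theta$. By the Bianchi identity, $\operatorname{str}(\Theta^2)$ is a closed 4-form. Since $H^4(Y)=0$, the form $\Omega_t$ is exact. Stokes' theorem gives
$$\int_Y\operatorname{str}(\Theta^2)\wedge\Omega_t=0.$$

The image of $\Theta$ over $\mathcal D$ is $t^n\theta+O(t^{n+1})$. Here $\theta$ is the leading term of the square of a lifted differential, which is the standard representative of $\mathrm{ob}$. The coefficient of $t^{2n}$ in the integral is $\int\operatorname{str}(\theta^2)\wedge\Omega_0$. This is $q(\mathrm{ob})$. ∎

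Choose an admissible subbundle $\Pi$. By Lemma 4.2, $\mathfrak c$ meets $\Pi$ only along the zero section. So the Thom class of $A^1/\Pi$ pulls back to $H^*(\mathfrak c,\mathfrak c\setminus M)$. Its cap product with $[\mathfrak c]$ defines
$$[M/B]^{\rm vir}\in H^{BM}_{2b+2}(M).$$

**Proposition 4.3.**

(a) *The Gysin restriction of $[M/B]^{\rm vir}$ to $u=0$ is the restriction of $[M_\beta]^{\rm vir}\times[S]$ to the open subset $M|_{u=0}\subset M_\beta\times S$.*

(b) *Where $\mathrm{Ext}^2=0$, the space $M$ is smooth over $B$, and the class is $[M]$ times the sign of the zero subspace.*

*Proof.* In (b), $\mathfrak c=\mathrm{Im}$, and the claim follows from (4).

The class is independent of $\Pi$ by Lemma 2.1. Embedding one resolution in another adds, topologically, an acyclic summand. This multiplies $\mathfrak c$ and $A^1/\Pi$ by the same complex vector bundle. So the class is also independent of the resolution.

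On $M_\beta$, take a self-dual resolution with middle term $E$, and take $\Pi=iE_{\mathbb R}$. Oh and Thomas [OT2] prove that the localised square root Euler class of an isotropic section equals the Euler class of $E_{\mathbb R}$ localised by the real part of the section. So our construction on $M_\beta$ gives $[M_\beta]^{\rm vir}$.

It remains to show that $u^![\mathfrak c]=[\mathfrak c']$ in $H^{BM}_*(\mathfrak c|_{u=0})$, where primes denote the constructions over $u=0$. Let $\mathfrak D\to\mathbb C$ be the deformation of $U$ to the normal cone $C_{M/U}$, with parameter $t$. The classes $u^![\mathfrak D]$ and $[\mathfrak D']$ agree over $t\ne0$. Their difference comes from $t=0$, so it is killed by $t^!$. Since Gysin maps commute,
$$u^![C_{M/U}]=[C_{M'/U'}].$$

Choose $A^\bullet$ so that the obstruction theory is a chain map. Then $C_{M/U}\times_MA^0\to\mathfrak c$ is an affine bundle. Pullback along it is an isomorphism on Borel–Moore homology and commutes with $u^!$. This proves (a). ∎

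## 5. Contributions of good curves

Let $R$ and $\mathcal E$ be the relative Douady spaces of good rational and good elliptic curves. For these curves $H^1(N_C)=0$. So $R$ is smooth over $B$ of relative dimension one, and $\mathcal E$ is étale over $B$. The nodal curves form a divisor $\Delta\subset R$ that is étale over $B$.

Let $\pi:\mathcal C\to R$ be the universal curve. It is smooth over $B$, and $\mathcal C\to\mathcal X$ is a fibrewise immersion. Let $N$ be its normal bundle. Writing $N_C$ also for the universal normal bundle of the curves, we have
$$0\to\pi^*T_{R/B}\to N_C\to N\to0.\tag{7}$$
On a fibre of $\pi$, the bundle $N$ is $\mathcal O(-1)^2$ or $\mathcal O(-1,0)\oplus\mathcal O(0,-1)$. Put
$$t_R=c_1(T_{R/B}),\qquad\omega=c_1(\omega_\pi),\qquad\delta=[\Delta].$$
As for any conic bundle, $\pi_*\omega^2=-\delta$.

We need an auxiliary space. The bundle $N_C^\vee$ is globally generated on each fibre and has five independent sections. Let $\tilde R\subset\mathrm{Gr}(2,\pi_*N_C^\vee)$ be the open set of planes $P$ for which $P\otimes\mathcal O_C\to N_C^\vee$ is injective at every point.

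The set $\tilde R$ meets every Grassmannian fibre. Over a connected component of $R\setminus\Delta$, its complement is the image of an irreducible incidence variety. So over each component of $R$, the complement contains at most one divisor, and such a divisor has nonzero class on the fibres. By the localisation sequence, **$H^2(R)\to H^2(\tilde R)$ is injective**.

Since $\det N_C=\omega_\pi$, over $\tilde R$ we have
$$0\to\omega_\pi\otimes\pi^*\det P\to N_C\to\pi^*P^\vee\to0.$$
Pushing forward gives $0\to T_{R/B}\to P^\vee\to\det P\to0$. Therefore
$$c_1(P^\vee)=t_R/2,\qquad\pi_*c_2(N_C)=-t_R.\tag{8}$$

**Lemma 5.1.** *In $H^2(R)$,*
$$\pi_*c_2(N)=t_R=2\delta-\pi_*c_2(T).\tag{9}$$
*Suppose $\alpha$ has degree $a$ on the fibres of $\pi$, and degrees $a_1,a_2$ on the two components over a component $\Delta_i$ of $\Delta$. Then*
$$\pi_*\alpha^2+a\,\pi_*(\alpha\omega)=\sum_ia_1a_2[\Delta_i].\tag{10}$$

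*Proof.* By (7), $c_2(N_C)=c_2(N)+t_R(\omega-t_R)$. With (8), this gives the first equality in (9).

In K-theory on $\mathcal C$, we have $T=\Omega_\pi^\vee+N_C$, with the derived dual. The first summand has $c_1=-\omega$, and its $c_2$ is the class of the nodes. So $\pi_*c_2(T)=\delta-\pi_*\omega^2-t_R$, which completes (9).

When $a_1\ne a_2$, let $D_i\subset\mathcal C$ be the divisor swept out by the first component over $\Delta_i$. The class
$$\alpha+\tfrac a2\omega+\sum_i\tfrac{a_1-a_2}2[D_i]$$
has degree zero on every component of every fibre. So it is pulled back from $R$. Since $\pi_*[D_i]^2=-[\Delta_i]$, we get
$$\pi_*(\alpha+\tfrac a2\omega)^2=-\tfrac14\sum_i(a_1-a_2)^2[\Delta_i].$$
Expanding gives (10). ∎

**Lemma 5.2.** *Stable maps of genus zero or one onto good curves, with multiplicities at most $d$, form open subsets of the relative moduli spaces. The following pieces are each open, and their virtual classes push forward as stated.*

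(a) *Maps of genus zero and degree $k$ onto fibres of $\pi$, with $n$ markings, give $k^{n-3}[\mathcal C\times_R\dots\times_R\mathcal C]$.*

(b) *Unmarked maps of genus one and degree $k$ onto fibres of $\pi$ give $\frac1{24k}\,t_R\cap[R]$.*

(c) *Maps as in (a) or (b), but with unequal positive degrees on the two components of a nodal curve, give zero.*

(d) *Unmarked maps of genus one and degree $k$ onto good elliptic curves give $\frac{\sigma(k)}k[\mathcal E]$.*

*Proof.* Let $f:\Gamma\to C$ be a surjection from a connected curve onto a good rational curve. Then $H^0(f^*N)=0$, so every deformation of $f$ factors through $\mathcal C$. Its composite to $R$ is constant on the domain. Near $f$, the moduli space is therefore the space of maps to fibres of $\pi$.

In (a), the pushforward has top degree, so it can be computed over a smooth fibre. The result is the Aspinwall–Morrison factor $k^{-3}$ [Vo], times a factor $k$ for each marking. In genus zero, (c) holds because these maps lie over $\Delta$, where the dimension is too small.

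In genus one, let $\mathbb E$ be the Hodge line bundle and $\lambda=c_1(\mathbb E)$. Mumford's relation gives $\lambda^2=0$. Use the obstruction theory relative to $B$ and the stack of domains, and pull back to $\tilde R$. The surjection $T|_C\to P^\vee\otimes\mathcal O_C$ induces a surjection
$$H^1(f^*T)\to P^\vee\otimes\mathbb E^\vee.$$

This map kills every obstruction class. Indeed, obstructions come from $H^1(f^*T_{\mathcal C/B})$, where the map factors through $d\pi$, and the constant map $\pi\circ f$ is unobstructed. As in cosection reduction [KL], the cone thus lies set-theoretically in the kernel. The virtual class is consequently
$$\big(\lambda^2-\lambda\,c_1(P^\vee)+c_2(P^\vee)\big)\cap[\mathrm{red}],$$
where $[\mathrm{red}]$ has dimension $\dim\tilde R+1$.

In (c), the pushforward is a top-degree class on the space of nodal curves with ordered components. It can be computed locally. Locally $P$ is trivial, so the class vanishes.

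In (b), the pushforward of $[\mathrm{red}]$ vanishes for dimension reasons. That of $-\lambda\cap[\mathrm{red}]$ is a multiple of $[\tilde R]$, which we compute over a smooth fibre. There $H^1(f^*N_C)=\mathbb E^\vee\oplus H^1(f^*\mathcal O(-1)^2)$, so the multiple is
$$\int_{[\overline M_1(\mathbb P^1,k)]^{\rm vir}}e\big(H^1(f^*\mathcal O(-1)^2)\big)=\frac1{12k}$$
by [GP]. Now (b) follows from (8) and the injectivity of $H^2(R)\to H^2(\tilde R)$.

In (d), $f$ is an étale cover, and $f_*\mathcal O$ is a sum of $k$-torsion line bundles. So $H^*(f^*N_C)=0$, and the moduli space is étale over $\mathcal E$ of the expected dimension. There are $\sigma(k)$ covers, each with $k$ automorphisms. ∎

The next lemma extends the absence of stable thickenings in [CT2] to all good curves.

**Lemma 5.3.** *Let $F$ be a stable sheaf with good support $C$ and multiplicities at most $d$. If $C$ is rational, then $F=\mathcal O_C$. If $C$ is elliptic, then $F$ is a stable bundle of degree one on $C$. In both cases $\mathrm{Ext}^2(F,F)=0$, and these sheaves form open subsets of $M$.*

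*On the rational part, $\tau_0(\gamma)=\pi_*\gamma$ and $\tau_1(\alpha)=-\frac12\pi_*(\alpha\omega)$. On the curve of stable bundles of fixed rank on a fixed elliptic $C$, the class $\tau_1(\alpha)$ has degree $\alpha\cdot C$.*

*Proof.* Call a sheaf *positive* if every nonzero quotient has $\chi>0$. Stable sheaves are positive. Positivity is preserved by quotients and extensions. For sheaves on $C$, it is also preserved by tensoring with a globally generated or numerically trivial line bundle.

The bundle $N_C^\vee$ is an iterated extension of such line bundles. In the elliptic case this holds because $H^0(N_C)=0$ makes $N_C$ semistable of degree zero.

Each $I_C^jF/I_C^{j+1}F$ is a quotient of $(F/I_CF)\otimes(N_C^\vee)^{\otimes j}$. So $I_CF$ is positive. It is also a proper subsheaf of $F$, so it is zero.

If $C$ is rational, a nonzero section of $F$ has as image the structure sheaf of a subcurve. This image has $\chi=1$, so $F=\mathcal O_C$. If $C$ is elliptic, $F$ is a stable bundle $V$ of some rank $k\le d$, and $\mathcal End\,V$ is the sum of all $k$-torsion line bundles [At].

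Sequence (5) also holds for $\mathcal O_C$ with $C$ nodal. It gives $\mathrm{Ext}^2=0$ in all cases. The same spectral sequence gives $\mathrm{Ext}^1=H^0(N_C)$ in the rational case and $\mathrm{Ext}^1=H^1(\mathcal End\,V)$ in the elliptic case. So $M$ is locally $R$, or locally the relative moduli space of bundles over $\mathcal E$.

On the rational part, the normalised universal sheaf is $\mathcal O_{\mathcal C}$. The formulas follow from Riemann–Roch and $c_1(N_C)=\omega$.

In the elliptic case, let $M_C$ be the moduli curve and $\mathcal V$ the normalised universal bundle on $C\times M_C$. The determinant identifies $M_C$ with $\mathrm{Pic}^1C$ [At]. Let $e$ be the degree of $\mathcal V$ on $\{\mathrm{pt}\}\times M_C$. Then $\deg\tau_1(\alpha)=e\,(\alpha\cdot C)$ and $c_1(\mathcal V)^2=2e-2$.

The normalisation gives $\mathrm{ch}_2(\mathcal V)=0$. The derived pushforward of $\mathcal End\,\mathcal V$ is $\mathcal O-T_{M_C}$, which has degree zero. So $2k\,\mathrm{ch}_2(\mathcal V)-c_1(\mathcal V)^2=0$, and $e=1$. ∎

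## 6. Proof of the Theorem

### The confining insertion

Over $u=0$, the space $Z$ is open in $\mathrm{Chow}_\beta(X)\times S$. After shrinking, the first projection extends to a continuous map $\mathrm{pr}:Z\to\mathbb P^N$. The equations
$$u=0,\qquad s=\iota(\mathrm{pr}(z))$$
cut out exactly $K$. Pull back the Thom classes of the origin in the ball and of the diagonal in $S\times S$. Their product is a class $\xi\in H^{2b}(Z,Z\setminus K)$, which has compact support.

By Proposition 3.2, $H_c^{2b}(\Sigma)=0$. So the image of $\xi$ in $H^{2b}_c(Z^c)$ comes from a class
$$\xi'\in H_c^{2b}(Z^g).$$

We apply $\xi'$ to three kinds of relative moduli spaces $\mathcal Y$, always keeping only the part over $Z$:

- the space $M$;
- spaces of stable maps of class $\beta'$, where $k\beta'=\beta$, mapped to $Z$ by $k$ times the cycle;
- spaces $\overline M_{0,1}(\beta_1)\times_{\mathcal X}\overline M_{0,1}(\beta_2)$, where $k_1\beta_1+k_2\beta_2=\beta$, mapped to $Z$ by $k_1z_1+k_2z_2$.

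The last kind carries the Gysin pullback of the product virtual class along the diagonal of $\mathcal X/B$. Each $\mathcal Y$ is proper over $Z^c$, by local projectivity of $\mathcal U$ and properness of addition.

The preimage of $K$ in $\mathcal Y$ is a copy of the corresponding moduli space $Y_0$ for $X$, embedded as a graph in $Y_0\times S$. The restriction of $[\mathcal Y/B]^{\rm vir}$ to $u=0$ is $[Y_0]^{\rm vir}\times[S]$. For $M$, this is Proposition 4.3(a). Capping with the Thom class of the graph gives $\xi\cap[\mathcal Y/B]^{\rm vir}=[Y_0]^{\rm vir}$. Therefore, for any $a\in H^*(\mathcal Y)$,
$$\int_{[Y_0]^{\rm vir}}a=\int_{[\mathcal Y/B]^{\rm vir}|_{Z^g}}\xi'\cup a.\tag{11}$$
All our insertions extend to $\mathcal Y$ by means of $\rho$. For $\tau_j$, we use the Chern character localised on the support of $\mathbb F$, which is proper over $M$.

Over $Z^g$, the pieces described in §5 are open and partition the moduli spaces. So they are also closed, and each is proper over $Z^g$.

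For $k\beta'=\beta$, restrict $R$ and $\mathcal E$ to the curves $C$ of class $\beta'$ with $kC\in Z^g$. Pull back $\xi'$ along $C\mapsto kC$, and define
$$r_{\beta'}=\xi'\cap[R]\in H_2(R),\qquad e_{\beta'}=\deg(\xi'\cap[\mathcal E]).$$

### Step 1: rational curves

By (11) and Lemma 5.2(a),(c),
$$GW_{0,\beta'}(\gamma_1,\dots,\gamma_n)=\sum_{j\beta''=\beta'}j^{n-3}\int_{r_{\beta''}}\prod_i\pi_*\gamma_i.$$
Comparison with (1) and induction on the degree give
$$\int_{r_{\beta'}}\prod_i\pi_*\gamma_i=n_{0,\beta'}(\gamma_1,\dots,\gamma_n).\tag{12}$$

### Step 2: nodal curves

Suppose $k_1\beta_1+k_2\beta_2=\beta$ with $k_i\ge1$. Consider good nodal curves with ordered components $C_1,C_2$ of classes $\beta_1,\beta_2$ and with $k_1C_1+k_2C_2\in Z^g$. Let $\mu(k_1,\beta_1;k_2,\beta_2)$ be the integral of $\xi'$ over this space. We claim that
$$\mu(k_1,\beta_1;k_2,\beta_2)=m_{\beta_1,\beta_2}.\tag{13}$$

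Apply (11) to spaces of the third kind. Then use Lemma 5.2(a),(c), and invert (1) in each factor. This shows that $s_{\beta_1}\cdot s_{\beta_2}$ is the integral of $\xi'$ over the refined intersection in $\mathcal X$ of the universal curves $\mathcal C_{\beta_1}$ and $\mathcal C_{\beta_2}$.

Over $Z^g$, the union of the two curves $C_1,C_2$ is good. There are three possibilities.

1. *They are the two components of a nodal curve.* The intersection is transverse, because this nodal curve has no first-order deformation in its fibre that preserves the node. The contribution is $\mu(k_1,\beta_1;k_2,\beta_2)$.

2. *$C_2$ is nodal and $C_1$ is one of its components.* The curve $C_1$ has normal bundle $\mathcal O(-1)$ in the second surface. So the section of $N_{C_1}$ maps to a nonzero section of $N|_{C_1}=\mathcal O\oplus\mathcal O(-1)$, which vanishes nowhere. The intersection is clean along $C_1$, with excess bundle $\mathcal O(-1)$. The contribution is $-\mu(k_1+k_2,\beta_1;k_2,\beta_2-\beta_1)$. There is a symmetric term with the indices exchanged.

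3. *$C_1=C_2$.* The excess bundle is $N$. By (9) and (12), the contribution is
$$\sum_{\beta_3+\beta_4=\beta_1}\mu(k_1+k_2,\beta_3;k_1+k_2,\beta_4)-n_{0,\beta_1}(c_2(X)).$$

Case 2 requires $\beta_1\ne\beta_2$, and case 3 requires $\beta_1=\beta_2$. The resulting identities are exactly the recursion (3). Induction on $H\cdot(\beta_1+\beta_2)$ proves (13).

### Step 3: elliptic curves

By (11) and Lemma 5.2,
$$GW_{1,\beta'}=\sum_{j\beta''=\beta'}\Big[\frac{\sigma(j)}j\,e_{\beta''}+\frac1{24j}\int_{r_{\beta''}}t_R\Big].$$
By (9), (12) and (13),
$$\int_{r_{\beta''}}t_R=\sum_{\beta_1+\beta_2=\beta''}m_{\beta_1,\beta_2}-n_{0,\beta''}(c_2(X)).$$
Comparison with (2) and induction give
$$e_{\beta'}=n_{1,\beta'}.\tag{14}$$

### Step 4: stable sheaves

By Lemma 5.3, the space $M|_{Z^g}$ has one rational part, and one elliptic part for each equation $k\beta'=\beta$. By Propositions 2.3 and 4.3(b), the virtual class is the fundamental class on the rational part. It is minus the fundamental class on each elliptic part.

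On an elliptic part, both $\xi'$ and the classes $\tau_0(\gamma_i)$ are pulled back from $\mathcal E$, which has dimension $b$. So these parts contribute nothing to primary invariants. Equations (11) and (12) prove (A).

For (B), equations (11) and (14) and Lemma 5.3 give
$$\int_{[M_\beta]^{\rm vir}}\tau_1(\alpha)=-\frac12\int_{r_\beta}\pi_*(\alpha\omega)-\sum_{k\beta'=\beta}(\alpha\cdot\beta')\,n_{1,\beta'}.$$
Each nodal curve has two orderings of its components. So (10), (12) and (13) give
$$(\alpha\cdot\beta)\int_{r_\beta}\pi_*(\alpha\omega)=-n_{0,\beta}(\alpha^2)+\frac12\sum_{\beta_1+\beta_2=\beta}(\alpha\cdot\beta_1)(\alpha\cdot\beta_2)\,m_{\beta_1,\beta_2}.$$
Substituting proves (B). ∎
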